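\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}

\title{The Smoothed Growth Factor of Gaussian Elimination\\ with Partial Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be obtained from an $n\times n$ matrix $\bar A$ of norm at most one by adding Gaussian noise of standard deviation $\sigma$ to each entry. Sankar, Spielman and Teng showed that $O(\log(n/\sigma))$ extra bits suffice for Gaussian elimination without pivoting on $A$, and asked what happens under partial pivoting. We prove that under partial pivoting the logarithm of the growth factor, for the worst $\bar A$, has order
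\[
\min\Big\{n,\ \log n+\log(1/\sigma)\,\log\Big(2+\frac{\log^2 n}{\log(1/\sigma)}\Big)\Big\}
\]
for every $\sigma\le 1/2$. In particular, the smoothed growth factor is not polynomial: for $\sigma=1/n$ it is $n^{\Theta(\log\log n)}$, which matches a recent upper bound of Urschel. This growth occurs for every sufficiently small perturbation, random or not. We also prove that the growth factor is unlikely to exceed $n^{O(\log n)}/\sigma$.
\end{abstract}

\section{Introduction}

In a smoothed analysis \cite{ST}, an adversary chooses an input, a little random noise is added, and the algorithm is judged on the result. Gaussian elimination with partial pivoting is a natural subject for such an analysis. It is the standard method for dense linear systems and is reliable in practice, although it can produce exponentially large entries. The classical examples of this failure are sensitive to perturbation \cite{EUZ}, and it has been expected that noise of inverse-polynomial size always reduces the growth to a polynomial.

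We show that this expectation is false, and we find the correct bound at every level of noise, up to a constant factor in the exponent.

The remainder of this section defines the growth factor, reviews earlier work and states the main theorem. Sections~\ref{sec:first} and~\ref{sec:second} contain two upper bounds. Section~\ref{sec:lower}, which is independent of them, constructs matrices whose growth survives perturbation. Section~\ref{sec:smoothed} combines these results and derives the smoothed precision. Three facts about Gaussian variables are left to the appendix.

\subsection{Growth factors and precision}

At each step, partial pivoting takes as pivot an entry of largest absolute value in the first remaining column. For a nonsingular $A$ this yields a factorization $LU$ of a row permutation of $A$, with $\|L\|_{\max}=1$. Here $\|\cdot\|_{\max}$ is the largest absolute value of an entry. Throughout, $\log$ has base $2$.

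\begin{definition}[Growth factor]
The growth factor of $A$ under partial pivoting is $\rho(A)=\|U\|_{\max}/\|A\|_{\max}$, where $U$ is computed in exact arithmetic.
\end{definition}

One always has $\rho(A)\le 2^{n-1}$. Following \cite{SST}, we measure the precision needed for $b_0$ bits of accuracy by Wilkinson's bound \cite{Wil}, which is $b_0+\mathrm{prec}(A)$ with
\[
\mathrm{prec}(A)=\log\big(5n\,\kappa(A)\,\|L\|_\infty\|U\|_\infty/\|A\|_\infty+3\big),
\qquad \kappa(A)=\|A\|_2\|A^{-1}\|_2 .
\]

\begin{definition}[Gaussian perturbation]
A Gaussian perturbation of $\bar A$ of variance $\sigma^2$ is a matrix $\bar A+\sigma G$, where the entries of $G$ are independent standard normal variables.
\end{definition}

\subsection{Prior work}

Let $A$ be a Gaussian perturbation of a matrix of norm at most one. Sankar, Spielman and Teng \cite{SST} proved that $\kappa(A)$ and the growth factors \emph{without} pivoting are usually polynomial in $n/\sigma$. They deduced that the expected precision is $b_0+O(\log(n/\sigma))$, and listed partial pivoting as their first open problem.

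For partial pivoting, Sankar \cite{San} proved that $\rho(A)\le(n/\sigma)^{O(\log n)}$ with high probability. In the average case $\bar A=0$, Huang and Tikhomirov \cite{HT} obtained a polynomial bound, and Urschel \cite{Urs} obtained $n^{1/2+o(1)}$. Urschel also proved the best smoothed bound to date.

\begin{theorem}[Urschel]\label{thm:urschel}
For every $\alpha>0$ there are $C_\alpha$ and $n_\alpha$ such that, for $n\ge n_\alpha$, $\|\bar A\|_2\le1$ and $0<\sigma<1$,
\[
\Pr\Big[\rho(\bar A+\sigma G)>n^{C_\alpha}\sigma^{-(2/\ln 2)\ln\ln n}\Big]<n^{-\alpha}.
\]
\end{theorem}

For inverse-polynomial $\sigma$ this is $n^{O(\log\log n)}$, and Urschel remarks that the correct behavior is likely $n^{O(1)}$.

In the other direction, Spielman and Yu \cite{SY} disproved the exponential tail bound conjectured in \cite{SST}. They showed that a Gaussian matrix has large growth with inverse quasi-polynomial probability. This leaves open whether polynomial growth holds with high probability.

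\subsection{Our results}

Define
\[
\Psi(n,\sigma)=\min\Big\{n,\ \log n+\log(1/\sigma)\,\log\Big(2+\frac{\log^2 n}{\log(1/\sigma)}\Big)\Big\}.
\]

\begin{theorem}[Smoothed growth factor of partial pivoting]\label{thm:main}
There are absolute constants $c,c',n_0>0$ such that the following hold for all $n\ge n_0$ and $0<\sigma\le1/2$.
\begin{enumerate}
\item[(a)] Every $n\times n$ matrix $\bar A$ with $\|\bar A\|_2\le1$ satisfies
\[
\Pr\big[\log\rho(\bar A+\sigma G)\le c'\,\Psi(n,\sigma)\big]\ge1-1/n .
\]
\item[(b)] Some $n\times n$ matrix $\bar A$ with $\|\bar A\|_2\le1$ satisfies
\[
\Pr\big[\log\rho(\bar A+\sigma G)\ge c\,\Psi(n,\sigma)\big]\ge1-2/n .
\]
\end{enumerate}
\end{theorem}

For $\sigma>1/n$, part (a) is Theorem~\ref{thm:urschel}. The rest is proved here. The theorem has three consequences.

\begin{enumerate}
\item For $\sigma=n^{-a}$, with any fixed $a>0$, the smoothed growth factor is $n^{\Theta(\log\log n)}$. So the $\log\log n$ in Theorem~\ref{thm:urschel} cannot be removed. By \cite{SST}, the same random matrices have polynomial condition number and polynomial growth without pivoting.

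\item For $\sigma\le n^{-\log n}$ the $\log\log n$ can be removed. Indeed, Theorem~\ref{thm:first} gives $\rho\le n^{O(\log n)}/\sigma$ with high probability for every $\sigma$. In the bounds of Sankar and Urschel, the exponent of $1/\sigma$ grows with $n$.

\item The precision bound $O(\log(n/\sigma))$ of \cite{SST} extends to partial pivoting when $\log(1/\sigma)$ is $O(\log n/\log\log n)$ or $\Omega(\log^2n)$, and fails between these ranges (Theorem~\ref{thm:precision}).
\end{enumerate}

The lower bound rests on the observation that a pivot search is a measurement. We arrange for the identity of the winning row to record the noise, and for that row to cancel the noise when it is subtracted from the others. The first upper bound limits how precise such measurements can become.

\section{Notation and Mathematical Preliminaries}

We write $a{:}b$ for $\{a,\dots,b\}$ and use such sets to index submatrices. The norm $\|M\|_\infty$ is the largest absolute row sum. The letter $c$ and the notation $O(\cdot)$ refer to positive absolute constants, which may change from line to line.

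Let $X$ be an $n\times w$ matrix, and consider elimination with pivot rows $p_1,p_2,\dots$. We never move rows. Let $B_s$ be the submatrix in rows $p_1,\dots,p_s$ and columns $1{:}s$, assumed invertible. Let $\Pi_s$ be the projection onto the span of the first $s$ columns that preserves coordinates $p_1,\dots,p_s$. Its nonzero columns form $X_{:,1:s}B_s^{-1}$. Put $E_s=I-\Pi_s$ and $E_0=I$.

The vector of multipliers $\ell_s$ is the vector in the span of the first $s$ columns that is $0$ at $p_1,\dots,p_{s-1}$ and $1$ at $p_s$. Partial pivoting chooses $p_s$ so that $\|\ell_s\|_\infty=1$, and we break ties by least index. Thus the pivots depend only on the spans of the leading columns. Let $X^{(s)}$ be the last $w-s$ columns after $s$ steps, with the pivot rows replaced by zeros. The following identities are standard forms of the Schur complement formula.

\begin{proposition}[Elimination]\label{pro:elim}
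We have $X^{(s)}=E_sX_{:,s+1:w}=XV$, where $V$ is the unique $w\times(w-s)$ matrix that ends in an identity block and is annihilated by rows $p_1,\dots,p_s$ of $X$. Moreover, $E_s=(I-\ell_se_{p_s}^T)E_{s-1}$. Rows $p_1,\dots,p_s$ of $E_s$ vanish, and every other row has a $1$ on the diagonal.
\end{proposition}

Under partial pivoting, put $\cE(X)=\max_{0\le s\le w}\|E_s\|_\infty$. By Proposition~\ref{pro:elim}, $\cE(X)\le2^w$, and $\rho(X)\le\cE(X)$ if $X$ is square.

\begin{proposition}[Perturbed multipliers]\label{pro:mult}
Suppose $\|\Pi_sZ\|_\infty\le1/2$. Every vector that lies in the span of the first $s$ columns of $(I+Z)X$ and vanishes at $p_1,\dots,p_{s-1}$ is a multiple of
\[
\ell_s+E_sZ(I+\Pi_sZ)^{-1}\ell_s .
\]
\end{proposition}
\begin{proof}
Write the vector as $x=(I+Z)v$ with $\Pi_sv=v$. Then $(I+\Pi_sZ)v=\Pi_sx=x(p_s)\ell_s$ and $E_sx=E_sZv$. Now use $x=\Pi_sx+E_sx$.
\end{proof}

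Let $\nu(M,x)$ be the number of eigenvalues of $M^TM$ below $x^2$. Equivalently, it is the least codimension of a subspace on which $\|Mv\|_2\ge x\|v\|_2$.

\begin{proposition}[Stacking]\label{pro:stack}
Let $M=\binom{M_1}{M_2}$, let $Z$ have orthonormal columns, and let $0<x,y\le1\le h$. Suppose $\|M_2\|_2\le h$ and $\|M_1v\|_2\ge x\operatorname{dist}(v,\operatorname{range}Z)$ for all $v$. Then
\[
\nu\big(M,\,xy/(3h)\big)\le\nu(M_2Z,y).
\]
\end{proposition}
\begin{proof}
Write $v=Zu+v'$ with $v'\perp\operatorname{range}Z$. On a subspace of codimension $\nu(M_2Z,y)$ we have $y\|u\|_2\le\|M_2Zu\|_2\le\|Mv\|_2+h\|v'\|_2$. Also $\|v'\|_2\le\|Mv\|_2/x$. Hence $\|v\|_2\le3h\|Mv\|_2/(xy)$ on that subspace.
\end{proof}

We also use Theorem 3.3 of \cite{SST}.

\begin{theorem}[Sankar--Spielman--Teng]\label{thm:sst}
If $M$ is a Gaussian perturbation of variance $\sigma^2$ of any $k\times k$ matrix, then $\Pr[\|M^{-1}\|_2\ge x]\le2.35\sqrt k/(x\sigma)$.
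\end{theorem}

Adding rows cannot decrease the least singular value, so the same bound holds for the pseudoinverse $M^\dagger$ when $M$ has $k$ columns and more than $k$ rows.

\section{An upper bound linear in $1/\sigma$}\label{sec:first}

We state the first bound for rectangular matrices, as Section~\ref{sec:second} needs that form.

\begin{theorem}[First upper bound]\label{thm:first}
Let $1\le w\le n\le N$ be integers with $N\ge2$. Let $X$ be a Gaussian perturbation of variance $\sigma^2\le1$ of an $n\times w$ matrix of $2$-norm at most $1$. Then
\[
\Pr\big[\cE(X)>\sigma^{-1}N^{c\log(2w)}\big]\le1/N .
\]
\end{theorem}

We may assume $n\ge2$. The proof counts the steps at which the choice of pivot is nearly tied. It shows that this count halves each time the tolerance is divided by a fixed power of $N$.

\begin{definition}[Close step]
Step $s$ is \emph{$\epsilon$-close} if some $i\notin\{p_1,\dots,p_s\}$ satisfies
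\[
1-|\ell_s(i)|\le\epsilon\,\|E_s^Te_i\|_1 .
\]
\end{definition}

If step $s$ is not $\epsilon$-close, then $\|E_s\|_\infty<1/\epsilon$.

In the next two lemmas, $X_0$ is a fixed $n\times w$ matrix of rank $w$, and $\mathcal Q$ is an axis-parallel cube of side $\delta$ inside $[-\frac1{2n},\frac1{2n}]^{n\times n}$. We apply partial pivoting to $(I+Y)X_0$ for $Y\in\mathcal Q$. Note that $\|Y\|_\infty\le1/2$ and $\|Y\|_2\le1/2$.

\begin{lemma}[Few pivot sequences]\label{lem:few}
The points $Y\in\mathcal Q$ that have at most $k$ steps that are $8n\delta$-close produce at most $n^{3k}$ different pivot sequences.
\end{lemma}
\begin{proof}
Put $\epsilon=8n\delta$. Fix a reference point $Y'\in\mathcal Q$ and let $X'=(I+Y')X_0$. For $Y\in\mathcal Q$ we have $X'=(I+Z)(I+Y)X_0$, where $Z=(Y'-Y)(I+Y)^{-1}$ and $\|Z\|_\infty\le\epsilon/4$.

Suppose step $s<n$ is not $\epsilon$-close for $Y$. Then $\|\Pi_s\|_\infty\le2\|E_s\|_\infty<2/\epsilon$, so Proposition~\ref{pro:mult} applies. The vector displayed there equals $1$ at $p_s$. At each $i\notin\{p_1,\dots,p_s\}$ its absolute value is at most
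\[
|\ell_s(i)|+(\epsilon/2)\|E_s^Te_i\|_1<1 .
\]
So $p_s$ is determined by $X'$ and $p_1,\dots,p_{s-1}$. The same is trivially true for $s=n$. The pivot sequence is therefore determined by the list of pairs $(s,p_s)$ for the close steps, and there are at most $(n^2+1)^k\le n^{3k}$ such lists.
\end{proof}

The next lemma bounds a volume by an algebraic degree, in the tradition of Demmel \cite{Dem}.

\begin{lemma}[Many close steps]\label{lem:close}
Fix a sequence $\pi=(p_1,\dots,p_w)$ and let $Y$ be uniform in $\mathcal Q$. The probability that the pivot sequence is $\pi$ and at least $k$ steps are $\epsilon$-close is at most $(n^{10}\epsilon/\delta)^k$.
\end{lemma}
\begin{proof}
Fix a set $S$ of $k$ steps and a witness $i_s$ for each $s\in S$. There are at most $n^{2k}$ choices. Define $B_s$, $\ell_s$ and $E_s$ using $\pi$, on the open set $\Omega$ of those $Y$ for which all $B_s$ are invertible. Put $g_s=\ell_s(i_s)$ and $f_s=E_s^Te_{i_s}$. By Proposition~\ref{pro:mult}, the gradient of $g_s$ with respect to $Y$ is
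\[
f_s\ell_s^T(I+Y)^{-T}.
\]
Let $\mathcal J$ be the $k$-dimensional volume spanned by these gradients. Column $p_s$ of $f_s\ell_s^T$ is $f_s$, while column $p_s$ of $f_{s'}\ell_{s'}^T$ is zero for $s'>s$. So the matrices $f_s\ell_s^T$ span volume at least $\prod_s\|f_s\|_2$. All singular values of $(I+Y)^{-1}$ exceed $1/2$, and hence
\[
\mathcal J\ge\prod_{s\in S}\frac{\|f_s\|_1}{2\sqrt n}.
\]

Let $\psi(x)=\min\{1,\epsilon/(1-|x|)\}$ when $0\le1-|x|\le2^n\epsilon$, and let $\psi(x)=0$ otherwise. Then $\int\psi\le2\epsilon(1+n\ln2)\le4n\epsilon$. On the event under study, $1\le\|f_s\|_1\le2^n$ and $0\le1-|g_s|\le\epsilon\|f_s\|_1$, so $\|f_s\|_1\psi(g_s)\ge1$. The probability of the event is thus at most
\begin{equation}\label{eq:area}
(2\sqrt n)^k\,\delta^{-n^2}\int_{\mathcal Q\cap\Omega}\mathcal J\prod_{s\in S}\psi(g_s)\,dY .
\end{equation}

By the Cauchy--Binet formula, $\mathcal J$ is at most the sum of the absolute values of the $k\times k$ minors of the derivative of $g=(g_s)_{s\in S}$. There are at most $n^{2k}$ minors. Take one, and fix the $n^2-k$ entries of $Y$ that do not index it. By Cramer's rule, each $g_s$ is a ratio of polynomials of degree at most $n$, with denominator $\det B_s$. By B\'ezout's theorem, a system $g=x$ has at most $n^k$ solutions in $\Omega$ at which the minor is nonzero. The change of variables formula then shows that this minor contributes at most $\delta^{n^2-k}n^k(4n\epsilon)^k$ to the integral in \eqref{eq:area}.

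Multiplying all the factors gives $(8n^{6.5}\epsilon/\delta)^k\le(n^{10}\epsilon/\delta)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Let $Y$ be uniform in $[-\delta_0/2,\delta_0/2]^{n\times n}$ and independent of $X$. By Lemma~\ref{lem:tv}, we can choose $\delta_0=\sigma N^{-c}\le1/n$ so that the laws of $X$ and $(I+Y)X$ are within $1/(2N)$ in total variation. We condition on $X$, which has rank $w$ almost surely, and study $(I+Y)X$.

Let $q=N^{23}$ and $\delta_j=\delta_0q^{-j}$. Let $T_j$ be the number of $8n\delta_j$-close steps, so that $T_0\le w$. Consider the event
\[
T_j\le w2^{-j}\quad\text{and}\quad T_{j+1}>w2^{-j-1}.
\]
With $k=\lfloor w2^{-j-1}\rfloor+1$, it implies $T_j\le2k$ and $T_{j+1}\ge k$. Partition the range of $Y$ into cubes of side $\delta_j$. In each cube, Lemmas~\ref{lem:few} and~\ref{lem:close} bound the conditional probability of the event by
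\[
n^{6k}(8n^{11}/q)^k\le(n^{20}/q)^k\le N^{-3}.
\]
With probability at least $1-1/(2N)$, the event occurs for no $j\le\log w$. Then $T_j=0$ for $j=\lfloor\log w\rfloor+1$, and so $\cE((I+Y)X)\le1/\delta_j\le q^{\log(2w)}/\delta_0$.
\end{proof}

\section{A second upper bound}\label{sec:second}

The second bound has a worse dependence on $\sigma$ and a better dependence on $n$.

\begin{theorem}[Second upper bound]\label{thm:second}
Let $A=\bar A+\sigma G$ be $n\times n$, with $\|\bar A\|_2\le1$ and $0<\sigma\le1$. For all integers $d\ge0$ and $N\ge n\ge2$,
\[
\Pr\Big[\rho(A)>\sigma^{-(2d+3)}N^{c(d+1+2^{-d}\log n)}\Big]\le1/N .
\]
\end{theorem}

We reduce the number of small singular values of the pivot blocks $B_t$ by appending new columns and then new pivot rows. This scheme comes from \cite{San,HT,Urs}. What we add is the option of stopping after $d$ rounds and finishing with Theorem~\ref{thm:first}.

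Fix $t\ge0$ and $w\ge1$ with $t+w\le n$. Let $W$ be the submatrix of $A$ in rows $p_1,\dots,p_t$ and columns $1{:}t+w$, and let $J$ be the set of the other rows. Let $V$ be the basis of $\ker W$ that ends in an identity block. Write $V=ZR$, where $Z$ has orthonormal columns and $R$ is upper triangular with positive diagonal, and put
\[
X=A_{J,1:t+w}\,Z .
\]
By Proposition~\ref{pro:elim}, the first $w$ columns of $A^{(t)}$, restricted to $J$, form $XR$. So the pivots of $X$ are $p_{t+1},\dots,p_{t+w}$.

The matrix $X$ is not Gaussian, because its rows have lost $t$ pivot searches. It nevertheless retains some Gaussian noise.

\begin{lemma}[Remaining noise]\label{lem:fresh}
Let $0<\gamma<1$ and let $G'$ be an independent copy of $G$. Put $A'=\bar A+\sigma(\sqrt{1-\gamma^2}\,G+\gamma G')$ and $X'=A'_{J,1:t+w}Z$, where $J$ and $Z$ are computed from $A$. The laws of $X$ and $X'$ are within $2n^2\gamma$ in total variation.
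\end{lemma}
\begin{proof}
For a sequence $\pi$ of $t$ rows, let $A^\pi$ agree with $A$ in those rows and with $A'$ in the others. Let $\mathcal F_\pi$ be the event that $\pi$ is the sequence of the first $t$ pivots of both $A$ and $A^\pi$. The pair $(A,A^\pi)$ is exchangeable. Exchanging its members preserves $\mathcal F_\pi$, and on that event it exchanges $X$ and $X'$. The events $\mathcal F_\pi$ are disjoint, so it suffices to show that their union has probability at least $1-2n^2\gamma$.

If none of them occurs, there are $i\in J$ and $s\le t$ with
\[
|A_{i,1:s}\,v_s|\le1\le|A'_{i,1:s}\,v_s|,\qquad v_s=B_s^{-1}e_s .
\]
Since $i\in J$, the vector $v_s$ equals the vector $v_s^{(i)}$ obtained by running partial pivoting on $A$ with row $i$ deleted. For fixed $i$ and $s$, this vector is independent of row $i$ of $A$ and of $A'$. By Lemma~\ref{lem:threshold}, the probability that $1$ or $-1$ lies between $A_{i,1:s}v_s^{(i)}$ and $A'_{i,1:s}v_s^{(i)}$ is at most $2\gamma$. Now sum over $i$ and $s$.
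\end{proof}

\begin{lemma}[One round]\label{lem:round}
Fix $t$ and $w$ as above, and $0<x\le1$. With probability $1-O(1/N)$, the inequality $\nu(B_t,x)\le w$ implies
\[
\nu\big(B_{t+w},\,x\sigma^2N^{-c}\big)\le\sqrt w
\qquad\text{and}\qquad
\nu\big(B_{t+w},\,x\sigma^3N^{-c\log(2w)}\big)=0 .
\]
(For $t=0$ we take $\nu(B_0,x)=0$.)
\end{lemma}
\begin{proof}
Each estimate below fails with probability $O(1/N)$. By Markov's inequality the Frobenius norm of $G$ is at most $N^2$, and so $\|A\|_2\le2N^2$.

We first treat the new columns, if $t>0$. Write $W=(B_t\ \ M)$ and condition on the first $t$ columns of $A$, which determine $p_1,\dots,p_t$. Let the columns of $Z_0$ be the left singular vectors of $B_t$ with singular value below $x$. If there are at most $w$ of them, then $M^TZ_0$ is a Gaussian perturbation of variance $\sigma^2$ with at least as many rows as columns. Theorem~\ref{thm:sst} gives $\nu(M^TZ_0,\sigma N^{-2})=0$. Proposition~\ref{pro:stack}, applied to $W^T$, bounds all $t$ singular values of $W$ from below, and we obtain
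\begin{equation}\label{eq:wide}
\|Wv\|_2\ge x\sigma N^{-c}\operatorname{dist}(v,\operatorname{range}Z)\quad\text{for all }v .
\end{equation}

We now treat the new rows, without conditioning on the first $t$ columns. Let $X_*$ consist of the $w$ pivot rows of $X$. We claim that
\begin{equation}\label{eq:star}
\nu(X_*,\sigma N^{-c})\le\sqrt w
\qquad\text{and}\qquad
\|X_*^{-1}\|_2\le\sigma^{-2}N^{c\log(2w)} .
\end{equation}
By Lemma~\ref{lem:fresh} with $\gamma=N^{-3}$, we may replace $X$ by $X'$. Given $A$, this is a Gaussian perturbation of variance $(\gamma\sigma)^2$ of a matrix of norm at most $2N^2$. The first claim follows from Lemma~\ref{lem:many}. For the second, we have
\[
\|X_*^{-1}\|_2\le\|X^\dagger\|_2\,\|XX_*^{-1}\|_2\le\|X^\dagger\|_2\,\sqrt n\,(1+\cE(X)).
\]
Theorem~\ref{thm:sst} bounds $\|X^\dagger\|_2$, and Theorem~\ref{thm:first}, applied after division by $2N^2$, bounds $\cE(X)$.

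Finally, apply Proposition~\ref{pro:stack} to $B_{t+w}$, with $M_1=W$ and $M_2Z=X_*$, using \eqref{eq:wide} and \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
As $\rho(A)\le2^{n-1}$, we may assume $d\le n$. Let $r_j=\lfloor n^{2^{-j}}\rfloor$ and $x_j=(\sigma^2N^{-c})^j$. We show by induction on $j\le d$ that $\nu(B_s,x_j)\le r_j$ for all $s$. This is trivial for $j=0$. To pass from $j$ to $j+1$, apply the first conclusion of Lemma~\ref{lem:round} with $w=\min\{r_j,s\}$ and $t=s-w$. At $j=d$ apply the second conclusion instead, which gives
\[
\|B_s^{-1}\|_2\le\sigma^{-(2d+3)}N^{c(d+1+2^{-d}\log n)}\quad\text{for all }s .
\]
We conclude with $\rho(A)\le\cE(A)\le1+\sqrt n\,\|A\|_2\max_s\|B_s^{-1}\|_2$. The total failure probability is $O(n^2/N)$. Replacing $N$ by a fixed power of $N$ completes the proof.
\end{proof}

\section{Matrices whose growth survives perturbation}\label{sec:lower}

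The result of this section is deterministic.

\begin{theorem}[Robust growth]\label{thm:robust}
There is an absolute constant $c_1$ with the following property. Let $d$, $K$ and $f$ be positive integers with $f\ge3K(d+6)$, and define $\lambda$ by $\log\lambda=2^{d+6}f$. For every $n\ge\lambda^2$ there is an $n\times n$ matrix $\bar A$ with $\|\bar A\|_2\le1$ such that, for every nonsingular $A$,
\[
\|A-\bar A\|_{\max}\le\lambda^{-c_1K}\quad\Longrightarrow\quad\rho(A)\ge\lambda^{(d-1)K}.
\]
\end{theorem}

The elimination will pass through $dK$ stages, each of which multiplies the remaining matrix by about $\lambda$. The amplification comes from a block bidiagonal system, as in Wright's examples \cite{Wri}. Most of the error keeps its relative size during a stage. The exception is an error that acts as a right factor $(I+\Delta)^{-1}$: below the diagonal, $\Delta$ is multiplied by $\lambda$. Left alone, this would end the growth after $O(K)$ stages.

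To prevent this, we offer the pivot search a family of rows whose entries vary as $\beta\xi-\beta^2/2$. Here $\xi$ is a linear function of $\Delta$, and $\beta$ runs over a grid. The winning row has $\beta\approx\xi$, and it carries in later columns a correction proportional to $\beta$. Correcting all the entries of $\Delta$ that matter squares the number of columns, so we do it only once every $K$ stages.

\subsection{Patterns and their copies}

Put
\[
\theta=2^f,\qquad b=2^{d+6},\qquad m=4\theta^2,\qquad \Lambda=\lambda^K,\qquad \tau=\Lambda^{-c_0},
\]
so that $\lambda=\theta^b$. We write $\Ot(x)$ for a scalar, vector or matrix whose entries are at most $\Lambda^cx$ in absolute value, where $c$ is an absolute constant that does not depend on $c_0$. We take $c_0$ to be a sufficiently large absolute constant. Then each of the finitely many terms $\Ot(\tau^{j+1})$ below is at most $\tau^j/10$.

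Let $H$ be the Sylvester--Hadamard matrix of order $m$, divided by $\sqrt m$. Then $H^2=I$, and the entries of $H$ are $\pm1/(2\theta)$. We divide coordinates into consecutive \emph{blocks} of length $m$, and let $H$ act on a longer vector block by block.

\begin{definition}[Pattern]
Let $r$ be a multiple of $m$. A \emph{pattern} of width $r$ consists of a matrix $C$ with $r$ columns and $\|C\|_\infty\le1$, and a set $\cD$ of pairs $(i,J)$ in which $i\in1{:}r$ and $J$ is a block that ends before $i$. A position $(i,j)$ is \emph{low} if the block of $j$ ends before $i$. It is \emph{protected} if $j\in J$ for some $(i,J)\in\cD$.
\end{definition}

\begin{definition}[Copy]
Let $\alpha,\omega\ge1$. An \emph{$(\alpha,\omega)$-copy} of the pattern $(C,\cD)$ is a matrix that, up to the order of its rows, has the form
\[
\begin{pmatrix}C+F\\F_0\end{pmatrix}(I+\Delta)^{-1},
\qquad
\|F\|_{\max}\le\alpha\tau^{10},\quad
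\|F_0\|_{\max}\le\alpha\tau^3,\quad
\|\Delta\|_{\max}\le\alpha\tau^3,
\]
where in addition $|\Delta_{ij}|\le\alpha\omega\tau^5$ at low positions and $|\Delta_{ij}|\le\alpha\tau^5$ at protected positions. The rows of $F_0$ are called \emph{spare}, and there may be any number of them.
\end{definition}

\subsection{Expanding a pattern}

Given a pattern $(C,\cD)$ of width $r$ and a number $\alpha\ge1$, we build a wider pattern $(C^+,\cD^+)$, called its \emph{expansion at scale $\alpha$}. Put
\[
q=bm|\cD|,\qquad R=q+r,\qquad h=(b+1)R .
\]
The expansion has width $h$. We assume $\alpha,h\le\Lambda$.

A vector $y\in\R^R$ begins with $b$ consecutive blocks $y_{g,1},\dots,y_{g,b}$ for each $g\in\cD$. We call these $q$ coordinates \emph{probes}, and write $s\in g$ if the probe $s$ belongs to $g$. The last $r$ coordinates form the \emph{payload} $u$, and are indexed like the columns of $C$. In this subsection and the next, $s$ denotes a probe and $i,j,k$ denote payload coordinates.

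Define the $R\times R$ matrix $D$ by
\[
(Dy)_{g,t}=\theta^{t-1-b}(y_{g,t}-Hy_{g,t-1}),
\qquad
(Dy)_J=u_J-\sum_{g=(i,J)\in\cD}Hy_{g,b},
\]
where $y_{g,0}=0$ and $J$ ranges over the payload blocks. Separating probes from payload, we write $D=\left(\begin{smallmatrix}D_1&0\\D_2&I\end{smallmatrix}\right)$. Define $T:\R^R\to\R^h$ by
\[
Ty=\big(\theta HDy,\ (\theta H)^2Dy,\ \dots,\ (\theta H)^bDy,\ y\big).
\]
As $b$ is even, $(\theta H)^b=\lambda I$.

For $g=(i,J)\in\cD$ and $j\in J$, let $\varphi_{g,j}\in\R^R$ have $H^{t-1}\hat e_j$ in block $(g,t)$ for each $t$, and zeros elsewhere. Here $\hat e_j\in\R^m$ is the unit vector at the position of $j$ within $J$. Let $\varphi_{sj}$ be the entry of $\varphi_{g,j}$ at $s\in g$, so that $|\varphi_{sj}|\le1$.

\begin{lemma}[Probes]\label{lem:probes}
Let $g=(i,J)\in\cD$, $s\in g$ and $j\in J$.
\begin{enumerate}
\item[(a)] $D$ is lower triangular, $D_{ss}\ge1/\lambda$, and the other entries of column $s$ are at most $D_{ss}/2$ in absolute value.
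\item[(b)] $\|D\|_{\max},\|HD\|_{\max}\le1$ and $\|T\|_{\max},\|D_1^{-1}\|_{\max}\le\lambda$.
\item[(c)] Column $s$ of $D_2D_1^{-1}$ is supported on $J$.
\item[(d)] $\|T(e_j+\varphi_{g,j})\|_\infty\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $s$ lies in block $(g,t)$, then $D_{ss}=\theta^{t-1-b}$, and the other nonzero entries of its column are $\pm\theta^{t-b}/(2\theta)$. This proves (a). Every $m\times m$ block of $D$ or $HD$ is $I$ or $H$ times a scalar in $[-1,1]$. Also
\[
y_{g,t}=\sum_{t'\le t}\theta^{b+1-t'}H^{t-t'}(Dy)_{g,t'} .
\]
These facts give (b) and (c). Finally, $D(e_j+\varphi_{g,j})$ equals $\hat e_j/\lambda$ in block $(g,1)$ and vanishes elsewhere, since in block $J$ it equals $\hat e_j-H^b\hat e_j=0$. This gives (d).
\end{proof}

Part (d) is the purpose of the probes. Up to a bounded error, the large vector $Te_j$ is a combination of the vectors $Te_s$ with $s\in g$, and the elimination meets those vectors first.

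Write a vector of $\R^h$ as $z=(w_1,\dots,w_b,y)$ with each part in $\R^R$, and abbreviate $a=w_b$. Let $\Sigma$ be the $r\times q$ matrix with $\Sigma_{is}=1$ if $s$ belongs to a pair of the form $(i,J)$, and $\Sigma_{is}=0$ otherwise. Let $P=(\Sigma\ \ I)$. We define a matrix $M$ by listing its rows as linear forms in $z$.

\begin{itemize}
\item The \emph{amplifier rows} are the coordinates of $w_1-\theta HDy$ and of $w_t-\theta Hw_{t-1}$ for $2\le t\le b$.

\item For each $g=(i,J)\in\cD$, each $s\in g$, and each $\beta\in\alpha\tau^5\cdot\{-h\lambda,\dots,h\lambda\}$, there is a \emph{ruler row}
\begin{equation}\label{eq:ruler}
\frac12\Big(a_s+\beta\Big(\lambda\sum_{j\in J}\varphi_{sj}u_j-\frac{u_i}{\tau}\Big)-\frac{\beta^2}{2\tau}\,y_s\Big).
\end{equation}

\item The \emph{output rows} are the coordinates of $CPa/(4R)$.
\end{itemize}

A ruler row differs from $a_s/2$ by $\Ot(\tau^4)$, and $\|P\|_\infty\le R$. So $\|M\|_\infty\le1+\theta R\le R^2$, and we set $C^+=M/R^2$.

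For each $g=(i,J)\in\cD$, we put into $\cD^+$ the $(b+1)^2$ pairs formed by the coordinate $u_i$ and one of the blocks $(g,1),\dots,(g,b),J$ in one of the parts $w_1,\dots,w_b,y$. All these blocks end before $u_i$. They contain the support of $Te_s$ for $s\in g$ and of $Te_j$ for $j\in J$.

\subsection{One stage of elimination}

\begin{lemma}[One stage]\label{lem:stage}
Let $\alpha,\omega,h\le\Lambda$, and let $X$ be an $(\alpha,\omega)$-copy of the expansion of $(C,\cD)$ at scale $\alpha$. Then the first $h-r$ pivots of $X$ are nonzero, and $X^{(h-r)}$ is $\lambda/(4R^3)$ times an $(h^4\alpha,\lambda\omega)$-copy of $(C,\cD)$.
\end{lemma}
\begin{proof}
Write
\[
R^2X=\widetilde M(I+\Delta)^{-1},\qquad
\widetilde M=\begin{pmatrix}M+R^2F\\R^2F_0\end{pmatrix}.
\]
Let $\Delta_k$ be the row of $\Delta$ for the coordinate $u_k$, and let $\Delta_u$ consist of these $r$ rows. Obtain $M_0$ from $\widetilde M$ by replacing $F$, $F_0$ and every $\beta$ by zero. Then $R^2X=M_0+\Ot(\tau^3)$.

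\medskip\noindent\emph{Step 1: the order of the pivots.}
We first eliminate in $M_0$. In its first $bR$ columns the amplifier rows form a unit lower triangular matrix, and every entry other than these diagonal ones is at most $1/2$ in absolute value. So the amplifier rows are chosen in order, and they leave the matrix $M_0T$.

In $M_0T$, the ruler rows for $s$ equal $(\lambda/2)e_s^TD$, and the output rows form $\lambda CPD/(4R)$. By Lemma~\ref{lem:probes}(a), the ruler rows for $s$ have the entry $\lambda D_{ss}/2\ge1/2$ in column $s$, and all other entries in that column are at most half as large. As $D$ is lower triangular, pivoting on a ruler row changes no later column. So the next $q$ pivots are ruler rows, one for each probe. At every step, the gap between the pivot and the rows not identical to it is at least $1/4$.

Each of these $h-r$ pivot blocks of $M_0$ has inverse $\Ot(1)$. Indeed, the amplifier block is lower triangular, and the blocks of its inverse are powers $(\theta H)^t$ with $t<b$. Its Schur complement $(\lambda/2)D_1$ is also lower triangular, and Lemma~\ref{lem:probes}(b) bounds its inverse. Triangularity gives the same bounds for their leading submatrices, and block inversion gives the claim.

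Now suppose the pivots of $R^2X$ have followed this order up to some step, with any choice among the ruler rows of each probe. A single application of the Schur complement formula shows that the current column differs from that of $M_0$ by $\Ot(\tau^3)$, which is less than $1/8$. So the next pivot follows the order too. By induction, the first $h-r$ pivots of $X$ are the amplifier rows and then one ruler row for each probe $s$. Let $\beta_s$ be the parameter of that row.

\medskip\noindent\emph{Step 2: the pivot search measures $\Delta$.}
Let $s\in g=(i,J)$, and put $\xi_{ks}=\Delta_kTe_s$. The vector $Te_s$ has $u=0$, so only low entries of $\Delta$ occur in $\xi_{ks}$, and $\xi_{ks}=\Ot(\tau^5)$. For $k=i$ only protected entries occur, and $|\xi_{is}|\le h\lambda\alpha\tau^5$. Hence some grid value $\beta$ is within $\alpha\tau^5/2$ of $\xi_{is}$.

By Proposition~\ref{pro:elim} and Step 1, the column searched at probe $s$ is $R^2Xv$, where $v=Te_s+\Ot(\tau^3)$ and the last $r$ coordinates of $v$ vanish exactly. This column equals $\widetilde Mz$ for $z=(I+\Delta)^{-1}v=Te_s+\Ot(\tau^3)$. Since $z=v-\Delta z$, the coordinates of $z$ satisfy
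\[
u_k=-\Delta_kz=-\xi_{ks}+\Ot(\tau^6),\qquad y_s=1+\Ot(\tau^3).
\]
Substitute these in \eqref{eq:ruler} and include the error $R^2Fz$. Twice the entry of the ruler row for $s$ with parameter $\beta$ is then
\[
a_s+\frac{\xi_{is}^2-(\beta-\xi_{is})^2}{2\tau}+\Ot(\tau^{10}).
\]
These entries are positive, and $a_s$ does not depend on $\beta$. The largest of them therefore has $(\beta_s-\xi_{is})^2\le(\alpha\tau^5/2)^2+\Ot(\tau^{11})$, and so
\begin{equation}\label{eq:read}
|\beta_s-\xi_{is}|\le\alpha\tau^5 .
\end{equation}

\medskip\noindent\emph{Step 3: the remaining matrix.}
Let $V$ consist of the last $r$ columns of $T$. It is the basis ending in an identity block for the kernel of the pivot rows of $M_0$. Let $\widetilde V$ be the corresponding basis for $\widetilde M$. The pivot rows of the two matrices differ by $\Ot(\tau^4)$, so $\widetilde V=V+\Ot(\tau^4)$. Let $W=\Ot(\tau^4)$ be the $q\times r$ matrix whose row $s$, for $s\in(i,J)$, is
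\[
\beta_s\Big(\lambda\sum_{j\in J}\varphi_{sj}e_j^T-\frac1\tau\,e_i^T\Big).
\]

Consider $z=\widetilde Vu$ with $\|u\|_\infty\le1$, and split its part $a$ into probe coordinates $a'$ and payload coordinates $a''$. The amplifier rows give $a=\lambda Dy+\Ot(\tau^{10})$. The chosen ruler rows give $a'=-Wu+\Ot(\tau^9)$. Hence $a''=\lambda u-D_2D_1^{-1}Wu+\Ot(\tau^9)$. So $Pa=\lambda Qu$ for a matrix
\[
Q=I-\lambda^{-1}(\Sigma+D_2D_1^{-1})W+\Ot(\tau^9)=I+\Ot(\tau^4).
\]
The kernel of the pivot rows of $X$ has the basis $(I+\Delta)\widetilde V$, whose last $r$ rows form $I+\Delta_u\widetilde V$. By Proposition~\ref{pro:elim},
\[
R^2X^{(h-r)}=\widetilde M\widetilde V(I+\Delta_u\widetilde V)^{-1}
=\big(\widetilde M\widetilde VQ^{-1}\big)(I+\Delta')^{-1},
\]
where $I+\Delta'=(I+\Delta_u\widetilde V)Q^{-1}$. Expanding this product gives
\begin{equation}\label{eq:delta}
\Delta'=\Delta_uV+\lambda^{-1}\Sigma W+\lambda^{-1}D_2D_1^{-1}W+\Ot(\tau^7).
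\end{equation}

\medskip\noindent\emph{Step 4: the errors in the rows.}
We examine $(4R/\lambda)\widetilde M\widetilde VQ^{-1}$, using $\|\widetilde VQ^{-1}\|_{\max}\le2\lambda$ and $8R^3\le h^3$. By the definition of $Q$, its output rows form $C+F'$, where $F'$ consists of rows of $(4R^3/\lambda)F\widetilde VQ^{-1}$. Thus $\|F'\|_{\max}\le8R^3h\alpha\tau^{10}\le h^4\alpha\tau^{10}$.

All other rows become spare. The old spare rows are bounded by $h^4\alpha\tau^3$ in the same way. The pivot rows are zero. An unchosen ruler row of $\widetilde M$ differs from a chosen one by $\Ot(\tau^4)$, so it becomes $\Ot(\tau^4)$, which is at most $\tau^3$.

\medskip\noindent\emph{Step 5: the entries of $\Delta'$.}
The vector $Te_j$ has a $1$ at $u_j$, and the rest of its support lies in $w_1,\dots,w_b$. So $(\Delta_uV)_{kj}=\Delta_kTe_j$ is an entry of $\Delta$ plus $\Ot(\tau^5)$. By \eqref{eq:delta}, $\|\Delta'\|_{\max}\le2\alpha\tau^3$.

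A probe $s\in(i,J)$ contributes to $D_2D_1^{-1}W$ only in rows $J$ and columns $J\cup\{i\}$, by Lemma~\ref{lem:probes}(c). None of these positions is low. It contributes to $\Sigma W$ only at $(i,i)$ and at the protected positions $(i,j)$ with $j\in J$. So at a low position $(k,j)$ that is not protected,
\[
|\Delta'_{kj}|\le|\Delta_kTe_j|+\tau^5\le2h\lambda\alpha\omega\tau^5 .
\]
At a protected position $(i,j)$, with $j\in J$ and $g=(i,J)$, we have
\begin{align*}
\Delta'_{ij}
&=\Delta_iTe_j+\sum_{s\in g}\varphi_{sj}\beta_s+\Ot(\tau^7)\\
&=\Delta_iT(e_j+\varphi_{g,j})+\sum_{s\in g}\varphi_{sj}(\beta_s-\xi_{is})+\Ot(\tau^7).
\end{align*}
Only protected entries of $\Delta$ occur in the first term. Lemma~\ref{lem:probes}(d) and \eqref{eq:read} now give $|\Delta'_{ij}|\le(2h+1)\alpha\tau^5$, with no factor of $\lambda$. These bounds are within those required of an $(h^4\alpha,\lambda\omega)$-copy.
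\end{proof}

\subsection{Joining the stages}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Start from the pattern $(I_m,\emptyset)$ and perform $d$ \emph{rounds}. In a round, first enlarge $\cD$ so that every low position is protected, and then expand $K$ times. The widths and the sets $\cD$ do not depend on the scales, which we choose below.

Call $r+m|\cD|$ the \emph{size} of a pattern. Enlarging $\cD$ leaves a size of at most $r^2$. An expansion multiplies the size by at most $2(b+1)^2\le b^5$, and $b^{5K}\le m$ by the assumption on $f$. So a round takes size $S$ to size at most $mS^2$, and the size after round $j$ is at most $m^{2^{j+1}-1}$. Since $m\le\theta^4$, the widths $h$ of the $dK$ expansions satisfy
\begin{equation}\label{eq:widths}
\max h\le m^{2^{d+1}}\le\lambda^{1/8},
\qquad
\prod h\le m^{K2^{d+2}}\le\Lambda^{1/4}.
\end{equation}
Let the scale of an expansion be the product of $h^4$ over all expansions performed after it. Then all scales lie in $[1,\Lambda]$, and the last one is $1$.

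An expansion adds $bR+q(2h\lambda+1)\le3h^2\lambda$ rows, and it at least triples the width. So the matrix of the final pattern has at most $m+6\lambda^{5/4}\le\lambda^2$ rows, and its $2$-norm is at most $\lambda$. Divide it by $\lambda$ and place it in the upper left corner of an $n\times n$ zero matrix. This is $\bar A$.

Let $c_1=10c_0+1$ and suppose $\|A-\bar A\|_{\max}\le\Lambda^{-c_1}$. The leading columns of $\lambda A$ form a $(1,1)$-copy of the final pattern, with $\Delta=0$. We undo the expansions one at a time by Lemma~\ref{lem:stage}. At each stage, the parameter $\alpha$ equals the scale chosen above. During the $K$ stages of a round, $\omega$ grows from $1$ to $\Lambda$. At the end of the round every low position is protected. The copy is then also an $(\alpha,1)$-copy of the pattern as it was before $\cD$ was enlarged, so the next round again begins with $\omega=1$.

After all $dK$ stages, the next $m$ columns form a copy of $(I_m,\emptyset)$ with $\alpha\le\Lambda$, multiplied by
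\[
\prod\frac{\lambda}{4R^3}\ \ge\ \frac{\lambda^{dK}}{\prod h^3}\ \ge\ \Lambda^{d-3/4}.
\]
The next pivot of $\lambda A$ is at least half this large. As $\|\lambda A\|_{\max}\le2$ and $\Lambda^{1/4}\ge4$, we obtain $\rho(A)\ge\Lambda^{d-1}$.
\end{proof}

For very small noise, a variant of Wilkinson's example is enough.

\begin{proposition}[Very small perturbations]\label{pro:wilk}
There is an absolute constant $c_2$ such that, for $2\le t\le n$, some $n\times n$ matrix $\bar A$ with $\|\bar A\|_2\le1$ has the following property. Every nonsingular $A$ with $\|A-\bar A\|_{\max}\le2^{-c_2t}$ satisfies $\rho(A)\ge(3/2)^{t-1}/4$.
\end{proposition}
\begin{proof}
Let $t\bar A$ vanish outside its leading $t\times t$ block. Let that block have $1$ on the diagonal and in the last column, $-1/2$ below the diagonal, and $0$ elsewhere. Its first $t-1$ pivots are diagonal and win by a margin of $1/2$, and the next pivot is $(3/2)^{t-1}$. The first $t-1$ pivot blocks have inverses with entries at most $2^t$. By the Schur complement formula, the perturbation changes each of the first $t$ searched columns by at most $2^{O(t)-c_2t}$. For large $c_2$ this is less than $1/4$, so the first $t-1$ pivot rows are unchanged and the bound follows.
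\end{proof}

\section{Smoothed Analysis of Partial Pivoting}\label{sec:smoothed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\mu=\log n$, $\zeta=\log(1/\sigma)\ge1$ and $x=\log(2+\mu^2/\zeta)$, so that $\Psi=\min\{n,\mu+\zeta x\}$.

(a) We always have $\log\rho\le n$. If $\zeta<\mu$, then $x\ge\log\mu$, and Theorem~\ref{thm:urschel} gives the claim. If $\zeta\ge\mu$, apply Theorem~\ref{thm:second} with $N=n$ and $d=\lceil x\rceil$. As $2^{-d}\mu^2\le\zeta$, it gives $\log\rho=O(\zeta x)$.

(b) With probability at least $1-1/n$ we have $\|G\|_{\max}\le3\sqrt{\ln n}$.

Suppose first that $\zeta x\le\mu$. Take $\bar A=0$ and use the determinant, as in \cite{Urs}. The variable $|\det G|$ is distributed as a product of independent chi variables $\chi_1,\dots,\chi_n$, and $\mathbb E\,\chi_j^{-1/2}\le cj^{-1/4}$. By Markov's inequality,
\[
\Pr\big[|\det G|\le n^{n/3}\big]\le n^{n/6}c^n(n!)^{-1/4}\le1/n
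\]
for large $n$. Some pivot of $G$ is at least $|\det G|^{1/n}$ in absolute value. So $\rho\ge n^{1/4}$ with probability at least $1-2/n$, which suffices.

Now suppose that $\zeta x>\mu$. For large $n$ this implies $\zeta\ge\sqrt\mu$, and hence $\|\sigma G\|_{\max}\le2^{-\zeta/2}$. Let $x_0$ be a large absolute constant. If $x\le x_0$, apply Proposition~\ref{pro:wilk} with $t=\min\{n,\lfloor\zeta/(2c_2)\rfloor\}$.

If $x>x_0$, put $\zeta'=\zeta/(2c_1)$ and $y=\min\{\zeta',\mu/2\}$, and choose
\[
d=\lfloor x/6\rfloor,\qquad K=\lfloor\zeta'/y\rfloor,\qquad f=\lfloor2^{-d-6}y\rfloor .
\]
Since $2^x\le2\mu^2/\zeta\le2\mu^{3/2}$, we have
\[
\frac yK\ge\frac{y^2}{\zeta'}\ge c\min\Big\{\sqrt\mu,\ \frac{\mu^2}{\zeta}\Big\}\ge c\,2^{x/3}\ge c\,4^d .
\]
For large $x_0$ this exceeds $3(d+6)2^{d+6}$, so $f\ge3K(d+6)$. The number $\lambda$ of Theorem~\ref{thm:robust} satisfies $y/2\le\log\lambda\le y$. Hence $\lambda^2\le n$ and $\zeta'/4\le K\log\lambda\le\zeta'$. In particular $\|\sigma G\|_{\max}\le\lambda^{-c_1K}$, and Theorem~\ref{thm:robust} gives $\log\rho\ge(d-1)\zeta'/4\ge c\,\zeta x$.
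\end{proof}

We can now give the counterpart for partial pivoting of Theorem 5.1 of \cite{SST}, together with a matching lower bound.

\begin{theorem}[Smoothed precision of partial pivoting]\label{thm:precision}
For $n\ge n_0$ and $0<\sigma\le1/2$,
\[
c\,\Psi(n,\sigma)\ \le\ \sup_{\|\bar A\|_2\le1}\mathbb E\big[\mathrm{prec}(\bar A+\sigma G)\big]\ \le\ c'\big(\Psi(n,\sigma)+\log(1/\sigma)\big),
\]
where $c,c'>0$ are absolute constants. The two sides have the same order when $\sigma\ge2^{-n}$.
\end{theorem}
\begin{proof}
We have $1\le\|L\|_\infty\le n$ and $\rho/n\le\|U\|_\infty/\|A\|_\infty\le n\rho$. Therefore
\[
\log(5\rho+3)\le\mathrm{prec}(A)\le\log(5n^3\kappa(A)\rho+3).
\]
The lower bound follows from Theorem~\ref{thm:main}(b). Part (a) and $\log\rho\le n$ give $\mathbb E\max\{0,\log\rho\}=O(\Psi)$. Integrating the tail in Theorem~\ref{thm:sst} and using $\mathbb E\|A\|_2\le1+n$ gives $\mathbb E\log\kappa(A)=O(\log(n/\sigma))$.
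\end{proof}

\section{Conclusions and open problems}

\subsection{Generality of results}

Theorem~\ref{thm:robust} assumes nothing about the perturbation except its size, and its proof does not use the rule for breaking ties. Taking $K=1$ shows that, for each fixed $a>0$ and large $n$, the growth factor is at least $n^{c\min\{a,1\}\log\log n}$ at every nonsingular matrix in some entrywise ball of radius $n^{-a}$, centered at a matrix of norm at most one. So no other distribution of noise of that size can restore polynomial growth.

The constants in the construction are very large. It rules out a polynomial smoothed bound, but it does not predict large growth in the dimensions met in practice. Also, Theorem~\ref{thm:precision} concerns Wilkinson's bound evaluated on the exact factors, as in \cite{SST}. We have not analyzed the errors of a particular floating point execution.

\subsection{Open Problems}

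\begin{itemize}
\item For $\sigma=1/n$, what is the constant in the exponent of $n^{\Theta(\log\log n)}$?
\item Our construction relies on exact comparisons among nearly equal entries. Is the smoothed growth factor polynomial if the pivot is drawn at random from the entries within a factor of two of the largest?
\item Is the smoothed growth factor of complete pivoting polynomial?
\end{itemize}

\appendix

\section{Gaussian random variables}

\begin{lemma}[Multiplicative noise]\label{lem:tv}
Let $X$ be as in Theorem~\ref{thm:first}, and let $Y$ be a fixed $n\times n$ matrix with $\|Y\|_{\max}\le\delta/2$, where $\delta\le1/n$. The laws of $X$ and $(I+Y)X$ are within $O(n^2\delta/\sigma)$ in total variation.
\end{lemma}
\begin{proof}
The singular values $s_i$ of $I+Y$ satisfy $|s_i-1|\le\|Y\|_2\le n\delta/2\le1/2$. For a column $x$ of $X$ with mean $\bar x$, the relative entropy of $(I+Y)x$ with respect to $x$ is
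\[
\frac{\|Y\bar x\|_2^2}{2\sigma^2}+\frac12\sum_i\big(s_i^2-1-2\ln s_i\big)=O(n^3\delta^2/\sigma^2).
\]
Sum over the independent columns and apply Pinsker's inequality.
\end{proof}

\begin{lemma}[Crossing a threshold]\label{lem:threshold}
Let $g$ and $g'$ be jointly Gaussian, with equal means, equal positive variances and correlation $\sqrt{1-\gamma^2}$. A fixed number $a$ lies between $g$ and $g'$ with probability at most $\gamma$.
\end{lemma}
\begin{proof}
Assume the variances are $1$. The variables $S=(g+g')/2$ and $T=(g-g')/2$ are independent. The variance of $S$ is at least $1/2$, so its density is at most $1/\sqrt\pi$. The variable $T$ is centered with variance at most $\gamma^2/2$, so $\mathbb E|T|\le\gamma/\sqrt\pi$. Hence $\Pr[|S-a|\le|T|]\le2\gamma/\pi$.
\end{proof}

The last lemma is a crude overcrowding estimate. Sharper ones appear in \cite{Ngu}.

\begin{lemma}[Many small singular values]\label{lem:many}
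Let $X$ be a Gaussian perturbation of variance $\sigma^2$ of any matrix with $w$ columns and between $w$ and $N$ rows. With probability at least $1-1/N$, every $w\times w$ submatrix $M$ of $X$ satisfies $\nu(M,\sigma N^{-4})\le\sqrt w$.
\end{lemma}
\begin{proof}
Put $k=\lceil\sqrt w\rceil$ and $y=\sigma N^{-4}$. If $\nu(M,y)\ge k$, then $\|Mv\|_2\le y\|v\|_2$ on a subspace of dimension $k$. In a basis matrix of that subspace, choose a set $S$ of $k$ rows whose minor is largest in absolute value. By Cramer's rule, the basis that restricts to the identity on $S$ has entries in $[-1,1]$. So each column of $M$ indexed by $S$ lies within $y\sqrt w$ of the span of the $w-k$ columns outside $S$.

For fixed $M$ and $S$, condition on the columns outside $S$. The event confines $k^2$ independent Gaussians of variance $\sigma^2$ to $[-y\sqrt w,y\sqrt w]$, so it has probability at most $(y\sqrt w/\sigma)^{k^2}$. There are at most $N^{w+k}\le N^{2k^2}$ choices of $M$ and $S$. The total probability is at most $(N^3y/\sigma)^{k^2}\le1/N$.
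\end{proof}

\end{document}
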